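# The Wong–Zakai limit for fractional Brownian motion with H ≤ 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study differential equations driven by approximations of fractional Brownian motion with Hurst index $H\le 1/4$, without weakening the noise. Every local approximation scheme averages instantly along all Lie brackets of the vector fields, and counterterms cannot prevent this. For volume-preserving analytic fields on a compact manifold, the limit is the abelianised equation. On a compact semisimple group, Wong–Zakai solutions at distinct times converge to independent Haar variables. The collapse proceeds through a cascade of time scales, which for $H<1/4$ and mesh $\varepsilon$ are exactly $\varepsilon^{(1-4H)(1-2H)^{k-1}}$, $k\ge1$.

## 1. Introduction

Let $B$ be a standard two-sided fractional Brownian motion (fBm) in $\mathbb R^d$. Let $B^\varepsilon$ be its piecewise linear interpolation on $\varepsilon\mathbb Z$, or its convolution with a smooth compactly supported probability density at scale $\varepsilon$. For smooth vector fields on a manifold $M$ without boundary, consider

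$$\dot Y_t=\sum_{i=1}^d V_i(Y_t)\,\dot B^{\varepsilon,i}_t+Z^\varepsilon(Y_t).\tag{1}$$

Here $Z^\varepsilon$ is a linear combination of finitely many fixed smooth fields, with deterministic coefficients of size $o(\varepsilon^{H-1})$. This allows a drift, and any counterterms smaller than the noise itself. We assume that (1) generates a flow of diffeomorphisms $\Phi^\varepsilon_t$, and ask for its limit as $\varepsilon\to0$.

### 1.1 Previous results

- If the $V_i$ commute and $Z^\varepsilon=0$, the limit is $\exp(B_t\cdot V)$ for every $H$ (Doss [6], Sussmann [17]).
- For $H>1/4$, the limit solves a rough differential equation (Lyons [13], Coutin–Qian [4]). For $H\le1/4$, the approximate Lévy areas diverge [4].
- Rough path lifts still exist for $H\le1/4$ (Lyons–Victoir [14], Unterberger [18], Nualart–Tindel [16]). Xu [19] constructed stationary, causal, self-similar lifts and asked which approximations converge to them.
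- No lift is local when $H\le1/4$. Chevyrev–Ferrucci [3] proved this for square-integrable lifts. Han [9] removed the moment assumption, which excludes local flows for the Heisenberg equation.
- Hairer [8] multiplied the mollified noise by $\varepsilon^{1/4-H}$, or by a logarithmic factor at $H=1/4$. He obtained a diffusion along the fields $[V_i,V_j]$. Later work on variance blow-up, such as [5, 7], also weakens the noise.

By scaling, Hairer's theorem describes (1) on a time window of length $\varepsilon^{1-4H}$. To my knowledge, the limit of (1) beyond that window had not been determined.

### 1.2 New results

From now on $0<H\le1/4$. Let $\mathfrak n$ be the linear span of the iterated brackets of the $V_i$ of length at least two. A *volume* is a measure with a smooth positive density.

**Theorem 1 (the limit).** Let $M$ be compact, let $Z^\varepsilon=0$, and let the $V_i$ preserve a volume $\mu$. Assume that $\mathfrak n$ generates a finitely generated $C^\infty(M)$-module. Let $P$ be the orthogonal projection of $L^2(\mu)$ onto the functions annihilated by $\mathfrak n$ in the sense of distributions. Then, for $f\in L^2(\mu)$ and $t>0$,

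$$\int_0^t f\circ\Phi^\varepsilon_s\,ds\longrightarrow\int_0^t (Pf)\circ\exp(B_s\cdot V)\,ds\qquad\text{in }L^2(\mathbb P\otimes\mu).$$

For piecewise linear $B^\varepsilon$, we also have $f\circ\Phi^\varepsilon_t\to(Pf)\circ\exp(B_t\cdot V)$ weakly in $L^2(\mathbb P\otimes\mu)$ at each fixed $t>0$.

The module assumption holds if $\mathfrak n$ has constant rank or finite dimension, or if the data are real analytic. On the range of $P$ the flows commute, so the limit is the Doss–Sussmann solution of the abelianised equation.

**Theorem 2 (arbitrary fields and counterterms).**

(a) If $\Phi^\varepsilon$ is tight in $C([0,T];C^1_{\rm loc})$ along some sequence $\varepsilon\to0$, then all the $V_i$ commute.

Now let $M$ be compact and connected, and let $\mathfrak n$ span every tangent space.

(b) Suppose the $V_i$ preserve a probability volume $\mu$ and $\operatorname{div}_\mu Z^\varepsilon$ is uniformly bounded. Then $t^{-1}\int_0^t f\circ\Phi^\varepsilon_s\,ds\to\int f\,d\mu$ in $L^2(\mathbb P\otimes\mu)$, for all $f\in L^2(\mu)$ and $t>0$.

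(c) If the $V_i$ preserve no common volume, then the Jacobian of $\Phi^\varepsilon_t$ tends to zero in measure on $\Omega\times M\times[0,T]$.

For example, (b) applies to the horizontal fields on the frame bundle of a closed oriented surface with nowhere vanishing curvature. So fBm rolled onto such a surface, as in [1], equidistributes instantly.

In the next two theorems, $M=G$ is a Lie group, the $V_i$ are left-invariant, $Z^\varepsilon=0$, and $B^\varepsilon$ is piecewise linear. The solution $Y^\varepsilon$ starts at the identity. This covers all linear equations. Let $K$ be the closed subgroup generated by $\exp\mathfrak n$.

**Theorem 3 (Lie groups).** If $K$ is not compact, then $Y^\varepsilon_t\to\infty$ in probability for every $t>0$. If $K$ is compact, then for $0<s_1<\dots<s_l$,

$$(B,Y^\varepsilon_{s_1},\dots,Y^\varepsilon_{s_l})\Longrightarrow\big(B,\ e^{B_{s_1}\cdot V}\kappa_1,\dots,e^{B_{s_l}\cdot V}\kappa_l\big),$$

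where the $\kappa_j$ are independent Haar variables on $K$, independent of $B$.

Let $K_0=\{e\}$. For $k\ge1$, let $K_k$ be the closed subgroup generated by the one-parameter groups of the brackets of lengths $2,\dots,k+1$. Put

$$\tau_1=\begin{cases}\varepsilon^{1-4H},&H<1/4,\\ 1/\log(1/\varepsilon),&H=1/4,\end{cases}\qquad \tau_{k+1}=\tau_k^{\,1-2H}.$$

**Theorem 4 (sharp time scales).** Let $G$ be compact and $k\ge0$. Suppose that $t_\varepsilon/\tau_{k+1}\to0$ and, if $k\ge1$, that $t_\varepsilon/\tau_k\to\infty$. Then $Y^\varepsilon_{t_\varepsilon}$ converges in law to Haar measure on $K_k$. If $K_k=G$, the first condition can be dropped.

For a ball rolled along planar fBm, $K_1=SO(2)$ and $K_2=SO(3)$. Its mixing time is therefore $\varepsilon^{(1-4H)(1-2H)}$ for $H<1/4$, and $|\log\varepsilon|^{-1/2}$ for $H=1/4$. Heuristically, the ball tilts by $\tau_1^H$ in time $\tau_1$ and forgets its spin, so $\tau_1^{-2H}$ such steps are needed. Power counting of iterated integrals only gives exponents affine in $H$, and so misses these scales.

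Arbitrarily long cascades occur. In $\mathfrak{so}(N)$, $N\ge3$, with the standard rotation generators $L_{ab}$, take $V_1=\sum_aL_{a,a+1}$ and $V_2=L_{12}$. Then $K=SO(N)$, while $K_k\subset SO(k+2)$.

**Method.** Theorems 1–3 follow from Theorem 6, an averaging theorem for all local schemes, including nonlinear ones. We write fBm as a superposition of Ornstein–Uhlenbeck processes, in the spirit of Carmona–Coutin [2]. The resulting field is reversible, which is a form of the reflection positivity in [11]. We can therefore use the forward–backward martingales of Lyons–Zheng [15] and variational estimates in the style of Kipnis–Varadhan [12]. No rough path theory is used.

**Scope.** The fixed-time results and the rates are proved for piecewise linear approximation without drift. I do not identify the one-point limit in Theorem 2(c), or the crossover laws at times $t\asymp\tau_k$.

## 2. A reversible representation of fBm

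Let $W^1,\dots,W^d$ be independent white noises on $\mathbb R\times(0,\infty)$. For $h\in L^2(0,\infty)$, put

$$X^i_t(h)=\int_{-\infty}^t\int_0^\infty\sqrt{2\lambda}\,e^{-\lambda(t-r)}h(\lambda)\,W^i(dr\,d\lambda).$$

Then $\mathbb E X^i_s(h)X^j_t(h')=\delta_{ij}\langle h,e^{-\lambda|t-s|}h'\rangle$. Thus $X$ is a stationary reversible Markov process. Let $\nu$ be the law of $X_0$. For $F\in L^2(\nu)$, the map $t\mapsto F(X_t)$ is continuous in $L^2$.

Let $c(\lambda)=(H/\Gamma(1-2H))^{1/2}\lambda^{-H-1/2}$. Since $2\int c^2(1-e^{-\lambda t})\,d\lambda=t^{2H}$, we may realise fBm as the $L^2$ limit

$$B_t-B_s=\lim_{a\downarrow0}\,(X_t-X_s)(c\mathbf 1_{(a,\infty)}).$$

Let $\mathcal F_t$ be generated by $W$ up to time $t$, and let $\mathcal G_t=\sigma(X_s:s\ge t)$. Increments of $B$ before $t$ are $\mathcal F_t$-measurable, and increments after $t$ are $\mathcal G_t$-measurable.

For $m\ge0$, let $h_m$ be the restriction of $c$ to $[2^m,2^{m+1})$, normalised in $L^2$. Put

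$$c_m=\langle h_m,c\rangle=c_02^{-mH},\qquad x_{m,i}=X^i(h_m),\qquad \partial_{m,i}=\partial/\partial x_{m,i}.$$

Under $\nu$, the $x_{m,i}$ are independent standard Gaussians.

Throughout, $t_n=n\varepsilon$ and $\theta(\lambda)=e^{-\varepsilon\lambda}$. We write $\|\cdot\|_p$ for $L^p$ norms over the probability space or over $\nu$.

## 3. An algebraic lemma

Let $\mathcal H$ be a real separable Hilbert space with norm $|\cdot|$. Let $\mathcal D\subset\mathcal H$ be a subspace and $V_i:\mathcal D\to\mathcal D$ linear maps. Define

$$\mathcal N_0=0,\qquad\mathcal N_1=\sum_{i,j}[V_i,V_j]\mathcal D,\qquad \mathcal N_{k+1}=\mathcal N_1+\sum_iV_i\mathcal N_k,\qquad\mathcal N=\overline{\textstyle\bigcup_k\mathcal N_k}.$$

Since $V_iLf=[V_i,L]f+LV_if$, the space $\mathcal N_k$ is spanned by the vectors $Lf$, where $f\in\mathcal D$ and $L$ is a bracket of length $2,\dots,k+1$.

On $\mathcal D$-valued polynomials in the $x_{m,i}$, define

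$$A_{m,i}=x_{m,i}-\partial_{m,i}-c_mV_i.$$

The operators $x_{m,i}-\partial_{m,i}$ commute with each other and with the $V_j$. Hence

$$[A_{m,i},A_{m,j}]=c_m^2\,[V_i,V_j].\tag{2}$$

For an integer $J\ge0$, put

$$\gamma_1=\sum_{m=0}^J2^{(1-4H)m},\qquad\gamma_{k+1}=\gamma_k^{1-2H}.$$

Because $H\le1/4$, every $\gamma_k$ tends to infinity with $J$. For a family of polynomials $\omega=(\omega_{m,i})_{m\le J,\,i\le d}$, write $\|\omega\|_w^2=\sum_{m,i}2^{-m}\|\omega_{m,i}\|_2^2$.

**Lemma 5.** Let $k\ge1$, $g\in\mathcal N_k$ and $q\ge0$. There are a constant $C$ and a finite-dimensional space $\mathcal D_0\subset\mathcal D$ with the following property. For every $J$ and every real polynomial $F$ of degree at most $q$,

$$Fg=\sum_{m\le J}\sum_iA_{m,i}\,\omega_{m,i},\qquad\|\omega\|_w\le C\gamma_k^{-1/2}\|F\|_2,$$

for some $\mathcal D_0$-valued polynomials $\omega_{m,i}$ of degree at most $q+k$.

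*Proof.* The Hermite expansion gives $\|(x_{m,i}-\partial_{m,i})F\|_2\le\sqrt{q+1}\,\|F\|_2$.

First let $g=[V_i,V_j]f$. The weights $w_m=2^{(1-4H)m}/\gamma_1$ sum to one, so (2) gives

$$Fg=\sum_{m\le J}w_mc_m^{-2}\,(A_{m,i}A_{m,j}-A_{m,j}A_{m,i})(Ff).$$

This has the required form, with

$$\|\omega\|_w^2\le C\sum_m w_m^22^{(4H-1)m}\|F\|_2^2=C\gamma_1^{-1}\|F\|_2^2.$$

Now assume the claim for $g\in\mathcal N_k$ and all $q$. Since $1\le\gamma_k\le2^{J+1}$, we can choose $m\le J$ with $2^m\le\gamma_k\le2^{m+1}$. Write

$$FV_ig=c_m^{-1}\big\{\big((x_{m,i}-\partial_{m,i})F\big)g-A_{m,i}(Fg)\big\}.$$

Apply the induction hypothesis to the first term. The resulting family satisfies

$$\|\omega\|_w\le C2^{mH}(\gamma_k^{-1/2}+2^{-m/2})\|F\|_2\le C\gamma_k^{H-1/2}\|F\|_2=C\gamma_{k+1}^{-1/2}\|F\|_2.$$

Linearity completes the induction. ∎

## 4. Every local scheme averages

A **local scheme** consists, for each $\varepsilon$, of random orthogonal operators $T_0,T_1,\dots$ on $\mathcal H$. We require an integer $R\ge0$ and a probability measure $\varrho$ on $[-R,R]$, both independent of $\varepsilon$, such that:

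- **(L)** $T_n$ is a strongly measurable function of the increments of $B$ on $[t_{n-R},t_{n+R+1}]$.
- **(C)** With $\bar B_n=\int B_{(n+s)\varepsilon}\,\varrho(ds)$, every $f\in\mathcal D$ satisfies
$$\sup_n\big\|T_nf-f-(\bar B_{n+1}-\bar B_n)\cdot Vf\big\|_2=o(\varepsilon^H).$$

Condition (C) prescribes only the first-order term of one step. Put $U_n=T_0T_1\cdots T_{n-1}$.

**Theorem 6.** For every local scheme, $g\in\mathcal N$ and $t>0$,

$$\varepsilon\sum_{0\le n<t/\varepsilon}U_ng\longrightarrow0\qquad\text{in }L^2(\Omega;\mathcal H).$$

Locality cannot be dropped. The adapted controls of [19, Section 7] satisfy (C) with $\varrho=\delta_{-1}$, and they converge to noncommutative rough flows.

For the proof, put $p_m=h_m/\lambda$ and

$$\xi^+_{n,m,i}=X^i_{t_{n+1}}(p_m)-X^i_{t_n}(\theta p_m),\qquad \xi^-_{n,m,i}=X^i_{t_{n+1}}(\theta p_m)-X^i_{t_n}(p_m).$$

The variables $\xi^+_{n,m,i}$ are independent of $\mathcal F_{t_n}$, and the variables $\xi^-_{n,m,i}$ are independent of $\mathcal G_{t_{n+1}}$. For fixed $n$ and sign, they are mutually independent, with variance $\int p_m^2(1-\theta^2)\le2\varepsilon2^{-m}$.

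Let $\hat T_n=T_{n-R}\cdots T_{n+R}$. By (C) and boundedness, any product of at most $2R+1$ steps moves a fixed vector of $\mathcal D$ by $o(1)$ in every $L^p$, $p<\infty$. All error terms below are uniform in $n\ge R$.

**Lemma 7.** For fixed $f\in\mathcal D$ and $(m,i)$,

$$\mathbb E\big[\xi^+_{n,m,i}(\hat T_nf-f)\mid\mathcal F_{t_n}\big]=2\varepsilon c_mV_if+o(\varepsilon)\quad\text{in }L^2.$$

*Proof.* Telescoping the product and using (C) gives

$$\hat T_nf-f=(\bar B_{n+R+1}-\bar B_{n-R})\cdot Vf+\mathcal R,\qquad\|\mathcal R\|_2=o(\varepsilon^H).$$

Shift time so that $t_n=0$. Write $\xi=\xi^+_{n,m,i}$, $\ell=(2R+1)\varepsilon$ and $\varphi(s)=\mathbb E\,\xi B^i_s$. Then $\varphi(s)=0$ for $s\le0$, while for $s\geq0$,

$$\varphi(s)=2\int_0^{s\wedge\varepsilon}\!\!\int e^{-\lambda(s+\varepsilon-2r)}h_m(\lambda)c(\lambda)\,d\lambda\,dr.$$

Hence $|\varphi'|\le C$, and $\varphi(s)=2\varepsilon c_m+O(\varepsilon^2)$ on $[\varepsilon,\ell]$. The average $\bar B_{n-R}$ involves only times $s\le0$, and $\bar B_{n+R+1}$ involves only times in $[\varepsilon,\ell]$. So the linear term contributes $2\varepsilon c_mV_if+O(\varepsilon^2)$.

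To treat $\mathcal R$, we replace $\xi$ by a much smaller variable with the same correlations. Let $I=[1/\varepsilon,2/\varepsilon]$ and $\chi=c\mathbf 1_I/\int_Ic^2$. Define

$$\tilde\xi=\int_0^\ell\!\int\frac{\varphi'(r)+\lambda\varphi(r)}{\sqrt{2\lambda}}\,\chi(\lambda)\,W^i(dr\,d\lambda).$$

The numerator is bounded on $[0,\ell]\times I$, and $\int\chi^2=C\varepsilon^{-2H}$. Thus $\|\tilde\xi\|_2\le C\varepsilon^{1-H}$. For $0\le s\le\ell$,

$$\mathbb E\,\tilde\xi B^i_s=\int c\chi\int_0^se^{-\lambda(s-r)}(\varphi'+\lambda\varphi)(r)\,dr\,d\lambda=\varphi(s).$$

So the Gaussian variable $\xi-\tilde\xi$ is independent of $\mathcal F_0\vee\sigma(B_s:0\le s\le\ell)$. By (L), $\mathcal R$ is measurable for this $\sigma$-field. Since $\tilde\xi$ is independent of $\mathcal F_0$, conditional Cauchy–Schwarz gives

$$\|\mathbb E[\xi\mathcal R\mid\mathcal F_0]\|_2=\|\mathbb E[\tilde\xi\mathcal R\mid\mathcal F_0]\|_2\le\|\tilde\xi\|_2\|\mathcal R\|_2=o(\varepsilon).\qquad∎$$

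*Proof of Theorem 6.* By density, assume $g\in\mathcal N_k$. Fix $J$ and write $g=\sum A_{m,i}\omega_{m,i}$ as in Lemma 5. Put

$$D_n^+=\sum_{m,i}\xi^+_{n,m,i}\,\omega_{m,i}(X_{t_n}),\qquad D_n^-=\sum_{m,i}\xi^-_{n,m,i}\,\omega_{m,i}(X_{t_{n+1}}).$$

Then $\mathbb E[D_n^+\mid\mathcal F_{t_n}]=0$, $\mathbb E[D_n^-\mid\mathcal G_{t_{n+1}}]=0$, and $\|D_n^\pm\|_2^2\le2\varepsilon\|\omega\|_w^2$.

*Step 1: two martingales.* Let $\bar n=\lfloor t/\varepsilon\rfloor$. With sums over $R\le n<\bar n$, set

$$I^+=\sum_nU_{n-R}D_n^+,\qquad I^-=\sum_nU_{n+R+1}D_n^-.$$

By (L), $U_{n-R}$ is $\mathcal F_{t_n}$-measurable, and $U_{\bar n+R}^{-1}U_{n+R+1}$ is $\mathcal G_{t_{n+1}}$-measurable. Thus $I^+$ is a sum of martingale differences, and $U_{\bar n+R}^{-1}I^-$ is a sum of reverse martingale differences. All the operators are isometries, so

$$\|I^\pm\|_2\le\sqrt{2t}\,\|\omega\|_w.\tag{3}$$

*Step 2: their difference.* We have $I^--I^+=\sum_nU_{n-R}\zeta_n$, where

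$$\zeta_n=\hat T_n(D_n^--D_n^+)+(\hat T_n-1)D_n^+.$$

Suppressing indices,

$$D_n^--D_n^+=\sum(\xi^--\xi^+)\,\omega(X_{t_{n+1}})+\sum\xi^+\big(\omega(X_{t_{n+1}})-\omega(X_{t_n})\big).$$

This is $O(\varepsilon)$ in every $L^p$. In the first sum,

$$\xi^--\xi^+=-(X^i_{t_n}+X^i_{t_{n+1}})\big((1-\theta)p_m\big)=-2\varepsilon X^i_{t_n}(h_m)+O(\varepsilon^{3/2}).$$

In the second sum, use Gaussian integration by parts and $\operatorname{Cov}(\xi^+_{n,m,i},X^i_{t_{n+1}}(h_m))=2\varepsilon+O(\varepsilon^2)$. Together these give, in $L^2$,

$$\mathbb E[D_n^--D_n^+\mid\mathcal F_{t_n}]=2\varepsilon\sum_{m,i}\big((\partial_{m,i}-x_{m,i})\omega_{m,i}\big)(X_{t_n})+o(\varepsilon).$$

The $D_n^\pm$ take values in $\mathcal D_0$, and the norm of $\hat T_n-1$ on $\mathcal D_0$ tends to zero in every $L^p$. Hence $\|\zeta_n\|_2=o(\sqrt\varepsilon)$. For the same reason, the first factor $\hat T_n$ in $\zeta_n$ can be removed at cost $o(\varepsilon)$. Expand $\omega_{m,i}$ in a basis of $\mathcal D_0$ and apply Lemma 7 to the remaining term. We obtain, in $L^1$,

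$$\mathbb E[\zeta_n\mid\mathcal F_{t_n}]=-2\varepsilon\sum_{m,i}(A_{m,i}\omega_{m,i})(X_{t_n})+o(\varepsilon)=-2\varepsilon g+o(\varepsilon).$$

*Step 3: conclusion.* The variable $\zeta_n$ is $\mathcal F_{t_{n+2R+1}}$-measurable. Split the sum $\sum_nU_{n-R}(\zeta_n-\mathbb E[\zeta_n\mid\mathcal F_{t_n}])$ according to $n$ modulo $2R+1$. Each part is a sum of martingale differences, so its $L^2$ norm is $o(1)$. With (3), this gives

$$\limsup_{\varepsilon\to0}\Big\|\varepsilon\sum_{n<t/\varepsilon}U_ng\Big\|_1\le\sqrt{2t}\,\|\omega\|_w\le C\gamma_k^{-1/2}.$$

Now let $J\to\infty$. The sums are uniformly bounded, so they also converge in $L^2$. ∎

## 5. Flows: proofs of Theorems 1 and 2

Fix a volume $\mu$, and take $\mathcal H=L^2(\mu)$ and $\mathcal D=C_c^\infty(M)$. Let $\mathcal J_t$ be the Jacobian of $\Phi_t^\varepsilon$. The operators

$$U(t)f=\mathcal J_t^{1/2}\,f\circ\Phi_t^\varepsilon$$

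are orthogonal. A vector field $L$ acts by the skew-symmetric operator $\hat L=L+\frac12\operatorname{div}_\mu L$, and $L\mapsto\hat L$ preserves brackets. We apply Section 4 to the operators $\hat V_i$. Then $\mathcal N^\perp$ consists of the $v\in L^2$ with $\hat Lv=0$ for all $L\in\mathfrak n$.

For $f\in\mathcal D$,

$$U(t)f-U(s)f=\int_s^tU(r)\big(\dot B^\varepsilon_r\cdot\hat V+\hat Z^\varepsilon\big)f\,dr.\tag{4}$$

The operators $T_n=U(t_n)^{-1}U(t_{n+1})$ satisfy (L). By scaling, the length of $B^\varepsilon$ over one cell is $O(\varepsilon^H)$ in $L^4$. The drift contributes $o(\varepsilon^H)$ per cell. Iterating (4) once therefore gives (C), with $\bar B_n=B^\varepsilon_{t_n}$.

Formula (4) also lets us replace sums by integrals. Theorem 6 thus gives

$$\int_0^tU(s)g\,ds\to0\quad\text{in }L^2(\mathbb P\otimes\mu),\qquad g\in\mathcal N.\tag{5}$$

*Proof of Theorem 2(a).* Let $g\in\mathcal N_1$. The quantity

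$$|U(s)g-g|^2=2|g|^2-2\int g\,\mathcal J_s^{1/2}\,g\circ\Phi^\varepsilon_s\,d\mu$$

is a continuous function of $\Phi^\varepsilon_s\in C^1_{\rm loc}$ and vanishes at the identity. Given $\delta>0$, tightness provides $t>0$ such that $\sup_{s\le t}|U(s)g-g|\le\delta$ with probability at least $1/2$ along the sequence. By (5), $|g|\le\delta$. Hence $\mathcal N_1=0$, so every $[V_i,V_j]$ vanishes. ∎

*Proof of Theorem 2(b).* Here $\mathcal N^\perp$ consists of the constants. For $f$ of mean zero, let $I_t=\int_0^tU(s)f\,ds$. Integration by parts gives

$$\int_0^tf\circ\Phi^\varepsilon_s\,ds=\mathcal J_t^{-1/2}I_t-\int_0^tI_s\,\partial_s\mathcal J_s^{-1/2}\,ds.$$

Since $\partial_s\log\mathcal J_s=(\operatorname{div}_\mu Z^\varepsilon)\circ\Phi^\varepsilon_s$ is bounded, the right side tends to zero by (5). ∎

*Proof of Theorem 2(c).* Suppose $0\ne v\in\mathcal N^\perp$. Because $\mathfrak n$ spans, we have locally $dv=v\alpha$ for a smooth one-form $\alpha$. So $v$ is smooth, nowhere zero, and determined by its value at one point. In particular $\mathcal N^\perp=\mathbb Rv$.

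Since $[V_i,\mathfrak n]\subset\mathfrak n$, we have $\hat V_iv\in\mathcal N^\perp$. Also $\hat V_iv\perp v$, so $\hat V_iv=0$. Then $v^2\mu$ is a common invariant volume, a contradiction. Thus $\mathcal N=\mathcal H$, and (5) with $g=1$ proves the claim. ∎

*Proof of Theorem 1.* Now $\hat V_i=V_i$ and $\mathcal N=\ker P$. Write $u(x)f=f\circ\exp(x\cdot V)$.

We first show that $P$ commutes with pullback by the flow $\Phi_t$ of any piecewise smooth control. This is Hermann's argument [10]. Choose module generators $L_1,\dots,L_q\in\mathfrak n$. Each $[V_i,L_a]$ is a smooth combination of the $L_b$. So the fields $\Phi_t^*L_a$ solve a linear ODE in $t$, and are obtained from the $L_b$ by an invertible smooth matrix. Hence $v\circ\Phi_t$ is annihilated by $\mathfrak n$ if and only if $v$ is. Pullback is orthogonal, so it commutes with $P$.

For smooth $f$, it follows that

$$\frac d{ds}\,Pu(sx)V_iu((1-s)x)f=Pu(sx)[x\cdot V,V_i]u((1-s)x)f=0.$$

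Duhamel's formula $\partial_iu(x)=\int_0^1u(sx)V_iu((1-s)x)\,ds$ then gives $P\partial_iu(x)f=PV_iu(x)f$. So with $b_t=B^\varepsilon_t-B^\varepsilon_0$, the derivative of $PU(t)u(-b_t)f$ vanishes. Therefore

$$U(t)Pf=u(b_t)Pf\longrightarrow u(B_t)Pf.$$

Applying (5) to $(1-P)f$ proves the first assertion. The second follows in the same way from Proposition 8 below. ∎

## 6. Fixed times

From now on $B^\varepsilon$ is piecewise linear and $Z^\varepsilon=0$. Thus $T_n=u(B_{t_{n+1}}-B_{t_n})$, where $u(x)$ is the orthogonal operator generated by $x\cdot V$.

Write $(X,X')=(X_0,X_\varepsilon)$ and $\Delta=B_\varepsilon$. On $L^2(\nu;\mathcal H)$, define

$$S\psi(X)=\mathbb E[u(\Delta)\psi(X')\mid X].$$

Exchanging $X$ and $X'$ preserves their joint law and changes the sign of $\Delta$. Since $u(-x)=u(x)^*$, the operator $S$ is a self-adjoint contraction. The Markov property gives $S^n\psi(X_0)=\mathbb E[U_n\psi(X_{t_n})\mid\mathcal F_0]$. Define the energy

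$$\mathcal E(\psi)=\frac1\varepsilon\langle\psi,(1-S)\psi\rangle=\frac1{2\varepsilon}\|u(\Delta)\psi(X')-\psi(X)\|_2^2.$$

For fixed $\psi$, continuity gives $\varepsilon\mathcal E(\psi)\to0$.

For $0<a\le1/\varepsilon$, let $E_a=\mathbf 1_{[1-a\varepsilon,1]}(S)$. Splitting the spectrum at $0$ and $1-a\varepsilon$ gives

$$\|S^n\psi\|_2^2\le\|E_a\psi\|_2^2+e^{-2an\varepsilon}\|\psi\|_2^2+\varepsilon\mathcal E(\psi).\tag{6}$$

**Proposition 8.** Let $g\in\mathcal N$ and $0\le s<t$. Let $\Psi_\varepsilon$ be uniformly bounded and $\mathcal F_s$-measurable, and let $F$ be a bounded measurable function of $(B_r)_{r\ge0}$. Then $\mathbb E[\Psi_\varepsilon F\,U(t)g]\to0$.

*Proof.* Let $\phi\in L^2(\nu)$ and $\psi=\phi g$. Approximate $r\mapsto\phi(X_r)$ in $L^2$ by step functions. Theorem 6 then gives $\varepsilon\sum_{n<1/(a\varepsilon)}U_n\psi(X_{t_n})\to0$ in $L^2$, for each fixed $a>0$.

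Put $n_a=\lfloor1/(a\varepsilon)\rfloor$. Conditioning on $\mathcal F_0$ shows that $n_a^{-1}\sum_{n<n_a}S^n\psi\to0$. On $[1-a\varepsilon,1]$ we have $n_a^{-1}\sum_{n<n_a}z^n\ge e^{-1}$. Hence $E_a\psi\to0$. Letting $a\to\infty$ in (6), we obtain

$$S^n(\phi g)\to0\quad\text{whenever }n\varepsilon\text{ stays bounded away from }0.\tag{7}$$

By density, and after complexifying, we may take $F=\exp(\mathrm i\sum_ly_l\cdot B_{r_l})$. Fix $0<\eta<t-s$, and let $n'=\lceil(t-\eta)/\varepsilon\rceil$ and $n=\lfloor t/\varepsilon\rfloor$. Factor $F=F_-F_0F_+$ according to the increments before $t_{n'}$, between $t_{n'}$ and $t_n$, and after $t_n$.

Then $\|F_0-1\|_2\le C\eta^H$. Also $\mathbb E[F_+\mid\mathcal F_{t_n}]=\phi_\varepsilon(X_{t_n})$, where $\phi_\varepsilon$ converges in $L^2(\nu)$ by stationarity. Finally $U(t)g-U_ng\to0$ in $L^2$. Conditioning on $\mathcal F_{t_{n'}}$ gives

$$\big|\mathbb E[\Psi_\varepsilon F\,U(t)g]\big|\le C\eta^H+C\|S^{n-n'}(\phi_\varepsilon g)\|_2+o(1).$$

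Apply (7) and let $\eta\to0$. ∎

*Proof of Theorem 3.* Let $\mu$ be right Haar measure and $\pi$ the right regular representation, so that $U(t)=\pi(Y_t^\varepsilon)$. Then $\mathcal N^\perp$ is the space of $K$-fixed vectors. The coefficients $\varphi(y)=\langle f,\pi(y)g\rangle$ lie in $C_0(G)$ and span a dense subspace of it.

If $K$ is not compact, there is no nonzero fixed vector, because coefficients vanish at infinity. Proposition 8 then gives $\mathbb E\varphi(Y^\varepsilon_t)\to0$ for all $\varphi\in C_0(G)$.

If $K$ is compact, put $\bar\varphi(y)=\int_K\varphi(y\kappa)\,d\kappa$. Proposition 8 gives

$$\mathbb E[\Psi_\varepsilon F\,(\varphi-\bar\varphi)(Y_t^\varepsilon)]\to0.$$

The group $K$ is normal in the closed group generated by the flows of the $V_i$, and the $V_i$ commute in the quotient. Hence $Y_t^\varepsilon\in e^{B^\varepsilon_t\cdot V}K$, and $\bar\varphi(Y^\varepsilon_t)\to\bar\varphi(e^{B_t\cdot V})$ almost surely.

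Take $t=s_l$ and $\Psi_\varepsilon=\prod_{j<l}\varphi_j(Y^\varepsilon_{s_j})$. Absorb $\bar\varphi_l(e^{B_{s_l}\cdot V})$ into $F$ and induct on $l$. This gives

$$\mathbb E\Big[F\prod_j\varphi_j(Y^\varepsilon_{s_j})\Big]\to\mathbb E\Big[F\prod_j\bar\varphi_j(e^{B_{s_j}\cdot V})\Big].$$

The limit is a probability law, so this proves convergence in law. ∎

## 7. The sharp time scales

In this section $\mathcal H=\mathcal D$ is finite-dimensional and the $V_i$ are skew-symmetric. By Duhamel's formula, all derivatives of $u(x)=e^{x\cdot V}$ are bounded on $\mathbb R^d$.

Take $J=\lfloor\log_2(1/\varepsilon)\rfloor$. Then $\gamma_k\asymp1/\tau_k$ and $\varepsilon\gamma_k\to0$. Constants are independent of $\varepsilon$, which is assumed small.

### 7.1 Vectors in $\mathcal N_k$ decay by time $\tau_k$

**Proposition 9.** For $k\ge1$, $g\in\mathcal N_k$ and all $\psi\in L^2(\nu;\mathcal H)$,

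$$|\langle g,S\psi\rangle|\le C\gamma_k^{-1/2}\big(\mathcal E(\psi)^{1/2}+\|\psi\|_2\big).$$

*Proof. Step 1: integration by parts.* Write $g=\sum A_{m,i}\omega_{m,i}$ as in Lemma 5. Put

$$\xi_{m,i}=X'^{\,i}\Big(\frac{\theta h_m}{1-\theta^2}\Big)-X^i\Big(\frac{\theta^2h_m}{1-\theta^2}\Big).$$

These variables are independent of each other and of $X$. Their variances are $\int h_m^2/(e^{2\varepsilon\lambda}-1)\le2^{-m}/(2\varepsilon)$.

The variable $x_{m,i}-\xi_{m,i}$ is independent of $X'$ and has the same covariances with $X$ as $x_{m,i}$. Its covariance with $\Delta^j$ is therefore $-c_m\delta_{ij}$. Gaussian integration by parts in this variable, conditionally on $X'$, gives

$$\langle A_{m,i}\omega_{m,i},S\psi\rangle=\mathbb E\big\langle\xi_{m,i}\,\omega_{m,i}(X),\,u(\Delta)\psi(X')-\psi(X)\big\rangle-c_m\mathbb E\langle\omega_{m,i}(X),r_i\rangle,$$

where $r_i=(\partial_iu(\Delta)-V_iu(\Delta))\psi(X')$. We could insert $\psi(X)$ because $\xi_{m,i}$ is centred and independent of $X$.

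By Cauchy–Schwarz, the first terms sum to at most $\|\omega\|_w\,\mathcal E(\psi)^{1/2}$ in absolute value. For the second terms, hypercontractivity and Cauchy–Schwarz give

$$\sum_{m\le J}c_m\|\omega_{m,i}\|_4\le C\varepsilon^{H-1/2}\|\omega\|_w.$$

It therefore suffices to prove

$$\|r_i\|_{4/3}\le C\varepsilon^{1/2-H}\big(\mathcal E(\psi)^{1/2}+\|\psi\|_2\big).\tag{8}$$

*Step 2: holonomy around a triangle.* Let $\Xi_0,\dots,\Xi_3$ be independent with law $\nu$. For $l=1,2,3$, set

$$X^{(l)}(h)=\Xi_0(\theta^{1/2}h)+\Xi_l((1-\theta)^{1/2}h),\qquad z_l=\Xi_l((1-\theta)^{1/2}c),\qquad\psi_l=\psi(X^{(l)}).$$

The $z_l$ are independent $N(0,\frac12\varepsilon^{2H}I)$ vectors. For $l\neq l'$, the triple $(X^{(l)},X^{(l')},z_{l'}-z_l)$ has the law of $(X,X',\Delta)$. Hence each

$$d_{ll'}=u(z_{l'}-z_l)\psi_{l'}-\psi_l$$

has $L^2$ norm $(2\varepsilon\mathcal E(\psi))^{1/2}$.

Identify $(X,X')$ with $(X^{(1)},X^{(2)})$, and define

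$$q(\eta)=u(-\eta)u(\eta+\Delta)\psi_2-u(\Delta)\psi_2.$$

Then $r_i=\partial_iq(0)$. Also $q(z_1-z_3)=u(z_3-z_1)d_{32}+d_{13}-d_{12}$, so

$$\|q(z_1-z_3)\|_2\le3(2\varepsilon\mathcal E(\psi))^{1/2}.$$

Fix $N\ge1$ with $(N+1)H\ge1/2$. Let $\tilde q$ be the degree-$N$ Taylor polynomial of $q$ at $0$, so that $|q-\tilde q|(\eta)\le C|\eta|^{N+1}|\psi_2|$. Let $\mathbb E_3$ integrate over $\Xi_3$ only, and put $\mathsf w=1+\varepsilon^{-H}|z_1|$. Equivalence of norms on polynomials of degree at most $N$, applied to $z\mapsto\tilde q(z_1-\varepsilon^Hz)$, gives

$$|r_i|\le C\varepsilon^{-H}\mathsf w^N\big(\mathbb E_3|\tilde q(z_1-z_3)|^2\big)^{1/2}\le C\varepsilon^{-H}\mathsf w^{2N+1}\Big(\big(\mathbb E_3|q(z_1-z_3)|^2\big)^{1/2}+\varepsilon^{1/2}|\psi_2|\Big).$$

All moments of $\mathsf w$ are bounded. Hölder's inequality now proves (8). ∎

### 7.2 Vectors orthogonal to $\mathcal N_k$ survive until time $\tau_{k+1}$

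**Proposition 10.** Let $k\ge0$ and $g\perp\mathcal N_k$. There are $\psi=\psi_\varepsilon\in L^2(\nu;\mathcal H)$ with $\|\psi-g\|_2\to0$ and $\mathcal E(\psi)\le C\gamma_{k+1}$.

The trial function is an exponential ordered by scale, as in the lifts of [16, 19]. The new feature is that its generators are truncated according to the scale.

*Proof. Step 1: truncated generators.* Let $\Pi_j$ be the orthogonal projection onto $\mathcal N_j$ for $0\le j\le k$, and let $\Pi_j=1$ for $j>k$. Skew-symmetry gives

$$\Pi_jV_i=\Pi_jV_i\Pi_{j+1},\qquad[V_i,V_l]=[V_i,V_l]\Pi_1.\tag{9}$$

Define the norm $|v|_*=\sum_{j=1}^{k+1}\gamma_j^{1/2}|\Pi_jv|$. Then $|\Pi_jv|\le\gamma_j^{-1/2}|v|_*$ for all $j\ge1$, and $|g|_*=\gamma_{k+1}^{1/2}|g|$.

Let $m$ range from $m_0=\lceil\log_2\gamma_{k+1}\rceil$ to $J$. Let $j=j(m)\in\{0,\dots,k\}$ be the least index with $\gamma_{j+1}\le2^m$. Put

$$V_i^{(m)}=(1-\Pi_j)V_i,\qquad(\alpha_m,\beta_m)=\begin{cases}(0,\ \gamma_1^{-1/2}),&j=0,\\(\gamma_{j+1}^{-1/2},\ \gamma_{j+2}^{-1/2}),&j\ge1.\end{cases}$$

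From (9) we obtain

$$|V_i^{(m)}v|_*\le C\gamma_{j+1}^H|v|_*,\quad|(V_i-V_i^{(m)})v|\le C\alpha_m|v|_*,\quad|[V_i,V_l^{(m)}]v|\le C\beta_m|v|_*.\tag{10}$$

In the first bound, only the indices $j'>j$ contribute to the norm, each with the factor $(\gamma_{j'}/\gamma_{j'+1})^{1/2}=\gamma_{j'}^H$. The second bound is immediate. For the third, use

$$[V_i,V_l^{(m)}]=[V_i,V_l]-V_i\Pi_jV_l+\Pi_jV_lV_i.$$

The sequence $\beta_m$ is nonincreasing, and

$$\sum_m\big(2^{m(1-2H)}\alpha_m^2+2^{m(1-4H)}\beta_m^2\big)\le C.\tag{11}$$

Indeed, the terms with $j(m)=0$ sum to at most one, by the definition of $\gamma_1$. If $j(m)=j\ge1$, then $2^m<\gamma_j$. Since $1-4H\le(1-2H)^2$, these terms sum to at most

$$C\big(\gamma_j^{1-2H}/\gamma_{j+1}+\gamma_j^{(1-2H)^2}/\gamma_{j+2}\big)=2C.$$

*Step 2: the trial function.* Let $b_m=X(c\mathbf 1_{[2^m,2^{m+1})})$ for $m<J$, and $b_J=X(c\mathbf 1_{[2^J,\infty)})$. Their coordinates have variances $\asymp2^{-2mH}$. Define

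$$\psi(b)=Q_JQ_{J-1}\cdots Q_{m_0}g,\qquad Q_m=Q_m(1),\qquad Q_m(s)=\exp(-s\,b_m\cdot V^{(m)}).$$

By (10), any product of factors $Q_m(s_m)$, with distinct $m$ and $s_m\in[0,1]$, has operator norm at most

$$\Lambda(b)=\exp\Big(C\sum_m\gamma_{j(m)+1}^H|b_m|\Big),$$

for both $|\cdot|$ and $|\cdot|_*$.

Call a centred Gaussian family $\tilde b$ *admissible* if $\|\tilde b_m\|_2\le C2^{-mH}$. We have $\sum_m(\gamma_{j(m)+1}2^{-m})^H\le C$. So by Jensen's inequality, each moment of $\Lambda(\tilde b)$ is uniformly bounded for admissible $\tilde b$. In particular, telescoping gives $\|\psi-g\|_2\le C2^{-m_0H}\to0$.

Let $\Theta_{m,i}=(\partial/\partial b_m^i+V_i)\psi$. Put $\Gamma_1=Q_J\cdots Q_{m+1}Q_m(s)$ and $\Gamma_2=Q_m(1-s)Q_{m-1}\cdots Q_{m_0}$. Duhamel's formula gives

$$\Theta_{m,i}=\int_0^1\big([V_i,\Gamma_1]+\Gamma_1(V_i-V_i^{(m)})\big)\Gamma_2\,g\,ds.$$

Expand $[V_i,\Gamma_1]$ by the Leibniz rule and the identity $[V_i,e^A]=\int_0^1e^{rA}[V_i,A]e^{(1-r)A}dr$. By (10),

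$$|\Theta_{m,i}(b)|\le C\Lambda(b)^2|g|_*\Big(\alpha_m+\sum_{m'\ge m}\beta_{m'}|b_{m'}|\Big).$$

For admissible $\tilde b$, it follows that $\|\Theta_m(\tilde b)\|_4\le C|g|_*(\alpha_m+2^{-mH}\beta_m)$. By (11),

$$\sum_m2^{m(1-2H)}\|\Theta_m(\tilde b)\|_4^2\le C\gamma_{k+1}.\tag{12}$$

*Step 3: the energy.* Let $\delta_m=b_m(X')-b_m(X)$, and write $\Delta=\delta_<+\sum_m\delta_m$. Using $1-\theta\le\min(1,\varepsilon\lambda)$, we get

$$\|\delta_m\|_2^2\le C\varepsilon2^{m(1-2H)},\qquad\|\delta_<\|_4^2\le C\varepsilon2^{m_0(1-2H)}\le C\varepsilon\gamma_{k+1}.$$

For $s\in[0,1]$, the family $b(s)=b+s\delta$ is admissible. Differentiating $u(s\Delta)\psi(b(s))$ gives

$$u(\Delta)\psi(X')-\psi(X)=\int_0^1u(s\Delta)\Big(\delta_<\cdot V\psi(b(s))+\sum_m\delta_m\cdot\Theta_m(b(s))\Big)ds.$$

The term containing $\delta_<$ has $L^2$ norm at most $C(\varepsilon\gamma_{k+1})^{1/2}$.

For the sum, fix $s$. The pairs $(b^i_m(s),\delta_m^i)$ are independent over $(m,i)$, and

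$$\operatorname{Cov}(b_m^i(s),\delta_m^i)=(s-\tfrac12)\operatorname{Var}\delta_m^i,\qquad\operatorname{Var}b^i_m(s)\ge\tfrac12\operatorname{Var}b^i_m.$$

Thus $\delta_m=\rho_mb_m(s)+\delta_m'$ with $|\rho_m|\le C\varepsilon2^m$. The $\delta'_m$ are centred, independent of each other and of $b(s)$, and satisfy $\|\delta'_m\|_2\le\|\delta_m\|_2$. Therefore

$$\Big\|\sum_m\delta_m\cdot\Theta_m(b(s))\Big\|_2\le C\Big(\sum_m\varepsilon2^{m(1-2H)}\|\Theta_m(b(s))\|_2^2\Big)^{1/2}+C\sum_m\varepsilon2^{m(1-H)}\|\Theta_m(b(s))\|_4.$$

Apply Cauchy–Schwarz to the last sum, using $\sum_{m\le J}\varepsilon2^m\le2$. By (12), the right side is at most $C(\varepsilon\gamma_{k+1})^{1/2}$. Hence $\mathcal E(\psi)\le C\gamma_{k+1}$. ∎

### 7.3 Proof of Theorem 4

Let $\pi$ be a finite-dimensional orthogonal representation of $G$, and let the $V_i$ act through it. Then $\mathcal N_k^\perp$ is the space of $K_k$-fixed vectors. With $n=\lfloor t_\varepsilon/\varepsilon\rfloor$,

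$$\mathbb E\,\pi(Y^\varepsilon_{t_\varepsilon})g=\int S^ng\,d\nu+o(1).$$

First let $k\geq1$ and $g\in\mathcal N_k$. Fix $\delta>0$ and put $a=\delta\gamma_k$, so that $1\le a\le1/(2\varepsilon)$ for small $\varepsilon$. For $\psi=E_ag$, we have $\langle g,S\psi\rangle\ge\frac12\|\psi\|_2^2$ and $\mathcal E(\psi)\le a\|\psi\|_2^2$. Proposition 9 gives

$$\|E_ag\|_2^2\le Ca/\gamma_k=C\delta.$$

Since $n\varepsilon\gamma_k\to\infty$, (6) yields $\limsup\|S^ng\|_2^2\le C\delta$. Hence $S^ng\to0$.

Next let $g\perp\mathcal N_k$, and take $\psi$ from Proposition 10. On $[-1,1]$ we have $(1-z^n)^2\le2n(1-z)$. Since $n\varepsilon\gamma_{k+1}\to0$,

$$\|S^ng-g\|_2\le2\|\psi-g\|_2+(2n\varepsilon\,\mathcal E(\psi))^{1/2}\to0.$$

If $K_k=G$, such a vector is fixed by all of $G$, and no condition on $t_\varepsilon$ is needed here.

Thus $\mathbb E\,\pi(Y^\varepsilon_{t_\varepsilon})$ converges to the projection onto the $K_k$-fixed vectors, which equals $\int_{K_k}\pi(\kappa)\,d\kappa$. The Peter–Weyl theorem completes the proof. ∎
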